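\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\kl}{\mathcal{L}}
\newcommand{\kf}{\mathcal{F}}
\newcommand{\mb}{\overline{\mu}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Char}{char}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{The $\mu$-Constant Problem in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

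\begin{abstract}
We study deformations of isolated hypersurface singularities in which the
number of $\ell$-adic vanishing cycles is constant, in equal or mixed
characteristic $p>0$. We prove an analogue of the theorem of L\^e and
Ramanujam. The prime-to-$p$ homotopy type of the link is constant if the
dimension is not two. That of the complement is constant in every dimension
(for plane curves, as far as solvable coverings are concerned).

Over the complex numbers the exclusion of surfaces was recently shown to be
unnecessary. We show that in positive characteristic it is necessary. For every
odd $p$ there are surface singularities of arbitrarily large multiplicity, with
infinite prime-to-$p$ local fundamental group, which deform to a double point
with simply connected link while the number of vanishing cycles and the Tjurina
number stay constant. For $p=2$ the same holds with the tame fundamental group.
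There are also counterexamples in mixed characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about families of isolated hypersurface singularities
$X_0=\{f=0\}$ of dimension $n\geq 1$ over an algebraically closed field $K$ of
characteristic $p>0$. We ask whether a family with constant Milnor number has
constant topological type. Over $\C$ this is the \emph{$\mu$-constant problem}.
Unlike the definitions of equisingularity by successive blow-ups, it makes sense
in every dimension.

Both terms need a translation. The colength of the Jacobian ideal depends on the
equation and does not notice the addition of a $p$-th power. Keeping it constant
does not even preserve the number of branches of a plane curve (Remark
\ref{rem:colength}). We use instead the number $\mb$ of $\ell$-adic vanishing
cycles of a smoothing. It depends only on the singularity, it is the usual
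Milnor number in characteristic zero, and it equals $2\delta-r+1$ for a plane
curve with $r$ branches. As topological type we take the prime-to-$p$ \'etale
homotopy types of the \emph{link} $X_0\smallsetminus\{0\}$ and of the
\emph{complement} of $X_0$. Our families are defined over a complete discrete
valuation ring, which may have mixed characteristic.

The first main result (Theorem \ref{thm:LR}) is that in a $\mb$-constant family
the type of the link is constant for $n\neq2$, and the type of the complement is
constant for $n\geq2$. For the complement of a plane curve we obtain the
constancy of the twisted cohomology and of the solvable coverings. We make no
assumption on $p$, and the monodromy may be wild.

For complex plane curves, $\mu$-constant and equisingular deformations are the
same, and Wahl \cite{Wa} proved that they form a smooth stratum. Campillo,
Greuel and Lossen \cite{CGL} carried equisingular deformations of plane curves
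over to arbitrary characteristic. Their paper is our starting point; it treats
the relation with the Milnor number only in characteristic zero. Over $\C$,
L\^e and Ramanujam \cite{LR} solved the $\mu$-constant problem for $n\neq2$, and
Fern\'andez de Bobadilla and Pe\l ka \cite{FP} proved that $\mu$-constant
families are equimultiple. The case $n=2$ stayed open for fifty years. It was
answered affirmatively in the recent preprint \cite{OA}, by an argument resting
on the Bogomolov--Miyaoka--Yau inequality. In arithmetic families, Bhatt, Gabber
and Olsson \cite{BGO} showed that prime-to-$p$ local fundamental groups are
constant over a dense open subset of the base.

The second main result (Theorem \ref{thm:counter} and Corollary
\ref{cor:counter}) is that for surfaces the answer in positive characteristic is
negative. For every odd $p$ we construct $\mb$-constant families in which the
prime-to-$p$ fundamental group of the link is infinite for the special fibre and
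trivial for the generic fibre. For $p=2$ the tame fundamental group jumps in the
same way. The multiplicity drops from an arbitrarily large number to $2$. A
small example is
\[
x^2y+y^2z+z^3x=4s^{13}\qquad\text{in characteristic }13,
\]
where Arnold's singularity $S_{12}$ deforms to $A_{12}$. We also obtain
counterexamples whose generic fibre has characteristic zero.

The first result is proved by showing that certain complexes of vanishing cycles
live in a single degree and have Euler characteristic zero. This way of proving
local acyclicity goes back to Deligne \cite{La}, and we rely on theorems of
Gabber and of H.~Kato. For the second result we use the polynomials
$f=x^ay+y^bz+z^cx$. Over $\C$ a cyclic group of order $abc+1$ acts freely on
$\{f=1\}$, and the quotient is one of Wahl's rational homology disks
\cite[Example 8.9]{SSW}. Our observation is that, if $abc+1$ is a power of the
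characteristic, then the surface $\{f=1\}$ is itself acyclic and has a single
singular point. Coverings of the link of $\{f=0\}$ are then obtained from
non-solvable groups.

In the last section we draw numerical consequences for plane branches, give
examples, and list the cases which remain open.

\section{Vanishing Cycles and the Milnor Number}\label{sec:mu}

This section collects the results on vanishing cycles which we use, and defines
$\mb$. Here $K$ is algebraically closed of any characteristic $p\geq0$.

Let $A$ be a complete discrete valuation ring with residue field $K$, and let
$S=\Spec A$. We fix an algebraic closure $\Omega$ of the fraction field and put
$\eta=\Spec\Omega$. Sheaves are \'etale sheaves of vector spaces over
$\Lambda=\F_\ell$, for a prime $\ell\neq p$. A \emph{local system} is a locally
constant sheaf of finite rank, and $\chi$ denotes the Euler characteristic.

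Let $B$ be the henselization of $\A^{n+1}_A$, $n\geq1$, at the origin $o$ of the
special fibre, and let $B_0$ be the special fibre of $B$. Let
$X_0=V(f)\subset B_0$ be smooth outside $o$. A \emph{deformation} of $X_0$ over
$A$ is a hypersurface $X=V(F)\subset B$ with $F|_{B_0}=f$. It is a
\emph{smoothing} if $X\times_S\eta$ has no singular point. All our data on $B$
come from an affine \'etale neighbourhood of $o$, and results on schemes of
finite type are applied to such a neighbourhood.

For a constructible complex $\kf$ on $B$ we have the complexes $R\Psi\kf$ and
$R\Phi\kf$ of nearby and vanishing cycles on $B_0$. Thus
$(R\Psi\kf)_o=R\Gamma(B\times_S\eta,\kf)$, and $R\Phi\kf$ is the cone of
$\kf|_{B_0}\to R\Psi\kf$. The complex $\kf$ is \emph{locally acyclic} if
$R\Phi\kf=0$.

\begin{proposition}\label{prop:tools}
\begin{enumerate}
\item Let $j:B\smallsetminus X\to B$ be the inclusion and $\kl$ a local system
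on $B\smallsetminus X$. If $R\Phi(j_!\kl)$ is supported at $o$, it is
concentrated in degree $n+1$. In particular, $R\Phi(\Lambda_X)$ is concentrated
in degree $n$.
\item Let $Y\to T$ be a morphism of finite type of noetherian schemes on which
$\ell$ is invertible. Assume that it is smooth outside a closed subscheme $Z$
which is quasi-finite over $T$. For a geometric point $y$ of $Y$ and a
generization $\theta$ of its image, let $\Phi_{y,\theta}$ be the corresponding
stalk of the vanishing cycles of $\Lambda$. Its formation commutes with base
change. If $\theta'$ is a generization of $\theta$, then
\[
\chi(\Phi_{y,\theta'})=\chi(\Phi_{y,\theta})+\sum_z\chi(\Phi_{z,\theta'}),
\]
where $z$ runs through the points of $Z$ over $\theta$ which specialize to $y$.
\item Let $v:Z\to Y$ be an open immersion of $S$-schemes of finite type and $y$
a closed point of the special fibre of $Y$. Let $\kl$ be a local system of rank
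$r$ on $Z$ which is trivialized by a Galois covering of degree invertible in
$K$. Then $\chi(R\Psi(v_!\kl)_y)=r\cdot\chi(R\Psi(v_!\Lambda)_y)$.
\item Let $v:Z\to B$ be an immersion with $Z$ smooth over $S$, and $\kl$ a local
system on $Z$. If $v_!\kl^\vee$ is locally acyclic, then so is $Rv_*\kl$, and
the formation of $Rv_*\kl$ commutes with restriction to the special fibre.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By theorems of Gabber, $j_!\kl[n+2]$ is perverse because $j$ is affine, and
$R\Phi[-1]$ preserves perversity; see \cite[\S4]{Il1} and \cite[\S2]{Il2}.
Moreover $R\Phi(\Lambda_X)=R\Phi(j_!\Lambda)[1]$.

(2) is \cite[Proposition 2.8]{Sa}, which builds on \cite{Or}.

(3) The sheaves $\kl$ and $\Lambda^r$ have the same wild ramification. Apply
\cite[Theorem 1.3]{Ka} to the identity element of the inertia group.

(4) Up to shift and twist, $Rv_*\kl$ is the Verdier dual of $v_!\kl^\vee$
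relative to $S$. Local acyclicity is universal by a theorem of Gabber
\cite[Corollary 6.6]{LZ}. The relative dual of a universally locally acyclic
complex is universally locally acyclic and commutes with base change
\cite[Proposition 3.4]{HS}.
\end{proof}

Consider the family $V(f+c_0x_0+\dots+c_nx_n+c_{n+1})$ over $\A^{n+2}_K$. Its
non-smooth locus has dimension $n+1$, since a singular point determines the
$c_i$. Hence the fibre over a geometric generic point $\theta_0$ is smooth. The
non-smooth locus is quasi-finite over the base near $o$.

\begin{definition}
The \emph{Milnor number} of $X_0$ is $\mb(X_0):=(-1)^n\chi(\Phi_{o,\theta_0})$.
\end{definition}

\begin{lemma}\label{lem:conservation}
For every deformation $X$ of $X_0$ we have
\[
\mb(X_0)=\dim R^n\Phi(\Lambda_X)_o+\sum_z\mb(X\times_S\eta,z),
\]
where $z$ runs through the singular points of $X\times_S\eta$. In particular,
$\mb(X_0)$ is the number of vanishing cycles of any smoothing, and it depends
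only on the isomorphism class of $X_0$.
\end{lemma}

\begin{proof}
Consider $V(F+c_0x_0+\dots+c_nx_n+c_{n+1})$ over $\A^{n+2}_A$. Let $\theta$ be a
geometric generic point of the base, and regard $\eta$ as a point of the zero
section. Proposition \ref{prop:tools}\,(2) for the pair $\theta_0,\theta$ gives
$(-1)^n\chi(\Phi_{o,\theta})=\mb(X_0)$. For the pair $\eta,\theta$ it gives the
formula, in view of Proposition \ref{prop:tools}\,(1).
\end{proof}

In characteristic zero $\mb$ is therefore the usual Milnor number
\cite[XVI]{SGA7}.

\begin{lemma}\label{lem:positive}
The number $\mb(X_0)$ is independent of $\ell$. It is positive if $X_0$ is
singular, and it equals $2\delta-r+1$ if $n=1$.
\end{lemma}

\begin{proof}
By finite determinacy \cite{BGM}, Artin approximation and Bertini's theorem,
$X_0$ is the only singularity of some projective hypersurface $Y$. Let $Y'$ be a
smooth hypersurface of the same degree. The pencil spanned by $Y$ and $Y'$ gives
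a smoothing, so $(-1)^n\mb(X_0)=\chi(Y')-\chi(Y)$. This proves the first and the
last assertion.

If $p>0$ and $X_0$ is singular, lift a polynomial equation of $X_0$ to a
polynomial over the Witt ring $W(K)$ without constant and linear terms. The
generic fibre is singular at the origin and has characteristic zero. Hence
$\mb(X_0)\geq1$ by Lemma \ref{lem:conservation}.
\end{proof}

\begin{remark}\label{rem:colength}
If the Jacobian ideal of $f$ has finite colength, this colength is $\mb(X_0)$
plus a Swan conductor \cite[XVI]{SGA7}. Its constancy says little about the
topology. For instance, $x^{p+1}+y^{p+1}+sx^p$ has colength $p^2$ for all $s$.
The curve has $p+1$ branches for $s=0$ and one branch for $s\neq0$.
\end{remark}

\section{Deformations with Constant Milnor Number}\label{sec:results}

From now on $p>0$. In this section we formulate the main results. They are
proved in Sections \ref{sec:proofLR} to \ref{sec:coverings}.

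Let $X_0$ be singular, and let $X$ be a deformation which contains the section
$\Sigma=V(x_0,\dots,x_n)$. Any other section can be moved to $\Sigma$ by a
translation. Let $B_\eta$ be the henselization of $\A^{n+1}_\Omega$ at the
origin. We put
\[
L=X\smallsetminus\Sigma,\qquad U=B\smallsetminus X,
\]
and denote the preimages of $X,L,U$ in $B_0$ and $B_\eta$ by the indices $0$ and
$\eta$. So $X_\eta$ is the \emph{germ} of the geometric generic fibre at the
section. The schemes $L_0,L_\eta$ are the links, and $U_0,U_\eta$ the
complements, of the two singularities. They are compared by the morphisms
\[
L_0\longrightarrow L\longleftarrow L_\eta,\qquad
U_0\longrightarrow U\longleftarrow U_\eta .
\]

\begin{definition}
The deformation $X$ is \emph{$\mb$-constant} if $\mb(X_\eta)=\mb(X_0)$.
\end{definition}

We write $\pi_1^{p'}$ for the maximal prime-to-$p$ quotient of the \'etale
fundamental group. A \emph{$p'$-covering} is a finite \'etale covering whose
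monodromy factors through $\pi_1^{p'}$ on each connected component, and
\emph{$p'$-local systems} are defined in the same way. The \emph{tame}
fundamental group $\pi_1^t(L_0)$ classifies the \'etale coverings which are
tamely ramified along every divisorial valuation centred at $o$.

\begin{definition}
A morphism $g:Z'\to Z$ is a \emph{$p'$-equivalence} if
\begin{enumerate}
\item[(i)] $H^i(Z,\kl)\to H^i(Z',g^*\kl)$ is bijective for all $i$, all
$\ell\neq p$ and all $p'$-local systems $\kl$ on $Z$, and
\item[(ii)] $g$ induces an isomorphism of the groups $\pi_1^{p'}$ of
corresponding connected components.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:LR}
Let $X$ be a $\mb$-constant deformation of an isolated hypersurface singularity
of dimension $n\geq1$, in equal or mixed characteristic.
\begin{enumerate}
\item If $n\neq2$, then $L_0\to L$ and $L_\eta\to L$ are $p'$-equivalences. If
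$n=2$, they induce isomorphisms on $H^*(\,\cdot\,,\F_\ell)$ for all $\ell\neq p$.
\item If $n\geq2$, then $U_0\to U$ and $U_\eta\to U$ are $p'$-equivalences. If
$n=1$, they satisfy {\rm(i)} and induce isomorphisms of the maximal prosolvable
quotients of $\pi_1^{p'}$.
\end{enumerate}
\end{theorem}

The next theorem shows that the exception in (1) cannot be removed. A surface
singularity is \emph{of type $A_{q-1}$} if it is isomorphic to
$\xi\zeta=\vartheta^q$. Let $q$ be a power of $p$. This singularity is the
quotient of the plane by $\mu_q$, and in characteristic $p$ the quotient map is
a universal homeomorphism. So in characteristic $p$ its link is simply connected
and its Tjurina number is $q$. In characteristic zero the fundamental group of
its link is $\Z/q$.

\begin{theorem}\label{thm:counter}
Let $n_1,n_2,n_3\geq2$ be pairwise coprime and prime to $p$, and let $M\geq2$.
There are a power $q$ of $p$ and an isolated surface singularity
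$X_0\subset(\A^3_K,0)$ with the following properties.
\begin{enumerate}
\item $X_0$ has Milnor number $q-1$, Tjurina number $q$, and multiplicity
greater than $M$.
\item $X_0$ has $\mb$-constant deformations with $X_\eta$ of type $A_{q-1}$,
both over $K[[s]]$ and over a finite extension of $W(K)$.
\item Let $G$ be the group of a connected Galois covering of $\P^1_K$ which is
branched over three points, with ramification indices $n_1,n_2,n_3$. Then $G$ is
a quotient of $\pi_1^t(L_0)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:counter}
For every odd $p$ there are $\mb$-constant deformations of surface singularities
in $3$-space, in equal and in mixed characteristic, such that
\[
\pi_1^{p'}(L_0)\ \text{ is infinite}\qquad\text{and}\qquad
\pi_1^{p'}(L_\eta)=1 .
\]
For $p=2$ there are such deformations with $\pi_1^t(L_0)$ infinite and
$\pi_1(L_\eta)$ trivial, respectively finite cyclic. In all cases the
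multiplicity of $X_0$ can be taken arbitrarily large, while $X_\eta$ is a double
point.
\end{corollary}

\section{Proof of the L\^e--Ramanujam Theorem}\label{sec:proofLR}

In this section $X$ is a $\mb$-constant deformation. We denote by $j:U\to B$,
$h:L\to B$ and $\sigma:\Sigma\to B$ the inclusions.

\begin{lemma}\label{lem:constant}
$L$ is smooth over $S$, and for every $\ell\neq p$ the sheaves $\Lambda_X$,
$h_!\Lambda$ and $j_!\Lambda$ are locally acyclic.
\end{lemma}

\begin{proof}
In Lemma \ref{lem:conservation} the point on $\Sigma$ already contributes
$\mb(X_0)$. By Lemma \ref{lem:positive} there is no other singular point, and
$R^n\Phi(\Lambda_X)_o=0$. So $\Lambda_X$ is locally acyclic by Proposition
\ref{prop:tools}\,(1). The sheaves $\Lambda_B$ and $\Lambda_\Sigma$ are locally
acyclic too. Finally, $h_!\Lambda$ and $j_!\Lambda$ are the kernels of the
surjections $\Lambda_X\to\Lambda_\Sigma$ and $\Lambda_B\to\Lambda_X$.
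\end{proof}

\begin{lemma}\label{lem:pi1}
\begin{enumerate}
\item If $n\geq3$, then $L$, $L_0$, $L_\eta$ are connected and simply connected.
\item If $n\geq2$, the Kummer coverings $\varepsilon^e=F$, $p\nmid e$, identify
the group $\pi_1^{p'}$ of each of $U$, $U_0$, $U_\eta$ with $\varprojlim\mu_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Grothendieck's purity theorem \cite[X, 3.3 and 3.4]{SGA2}: in a strictly
henselian local complete intersection, the complement of a closed subset of
codimension at least $3$ is connected and simply connected. This gives (1),
since $\Sigma$ has codimension $n$ in $X$.

For (2) let $Y_e=V(\varepsilon^e-F)\subset B\times\A^1$. This is a strictly
henselian local hypersurface. It is regular outside $\Sigma$, which has
codimension $n+1\geq3$ in it. So $Y_e\smallsetminus\Sigma$ is irreducible and
simply connected. In particular the Kummer covering is connected. Now take a
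Galois covering of $U$ of degree $e$ prime to $p$, and pull it back to the Kummer
covering. By Abhyankar's lemma the pull-back is unramified along
$\varepsilon=0$. By purity of the branch locus it extends to
$Y_e\smallsetminus\Sigma$, hence it is trivial. The same argument applies to
$U_0$ and $U_\eta$.
\end{proof}

\begin{proposition}\label{prop:LA}
Let $v:Z\to B$ be one of $j,h$, and let $\kl$ be a $p'$-local system on $Z$. If
$Z=L$ and $n=2$, assume that $\kl$ is constant. Then $v_!\kl$ is locally acyclic.
\end{proposition}

\begin{proof}
If $Z=L$ and $n\geq2$, then $\kl$ is constant, by assumption or by Lemma
\ref{lem:pi1}, and Lemma \ref{lem:constant} applies. Two cases remain: $Z=U$,
and $Z=L$ with $n=1$.

In both cases $R\Phi(v_!\kl)$ is supported at $o$. Indeed, $L$ is a smooth
relative divisor in $B\smallsetminus\Sigma$, and for $Z=U$ the sheaf $\kl$ is
tamely ramified along it \cite[XIII, 2.1.11]{SGA7}. The stalk of $v_!\kl$ at $o$
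is zero, so $R\Phi(v_!\kl)_o=R\Psi(v_!\kl)_o$. The extension by zero of the
constant sheaf from any connected component of $Z$ is a direct summand of
$v_!\Lambda$, hence locally acyclic. Applying Proposition \ref{prop:tools}\,(3)
to each component, we get
\[
\chi\bigl(R\Phi(v_!\kl)_o\bigr)=0 .
\]
It is now enough to show that this complex is concentrated in one degree. For
$Z=U$ this is Proposition \ref{prop:tools}\,(1).

For $Z=L$ and $n=1$ the complex is $R\Gamma(X\times_S\eta,h_!\kl)$. The scheme
$X\times_S\eta$ is a limit of affine curves over $\Omega$, so there is no
cohomology in degrees above $1$. It is connected because $\Lambda_X$ is locally
acyclic. The support of a global section of $h_!\kl$ is open and closed and does
not contain the point on $\Sigma$. So the section is zero, and only degree $1$
is left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LR}]
\emph{Step 1. Cohomology.} Let $Z$, $v$, $\kl$ be as in Proposition
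\ref{prop:LA}, and put $E=Rv_*\kl$. By Propositions \ref{prop:LA} and
\ref{prop:tools}\,(4), $E$ is locally acyclic and commutes with restriction to
$B_0$. Taking stalks at $o$ gives $H^*(Z,\kl)\cong H^*(Z_0,\kl)$.

The map $R\Gamma(Z,\kl)\to R\Gamma(Z_\eta,\kl)$ is the map from the special to
the geometric generic stalk of $\sigma^*E$. So we have to show that
$\sigma_*\sigma^*E$ is locally acyclic. The complex $E$ is an iterated extension
of
\[
j_!j^*E,\qquad h_!h^*E,\qquad \sigma_*\sigma^*E,
\]
and it suffices to treat the first two. For $Z=L$ they are $0$ and $h_!\kl$.

For $Z=U$ the first is $j_!\kl$. Let $G$ be the monodromy group of $\kl$, and
let $I\subset D\subset G$ be the inertia and decomposition groups along a
component of $L$. By Abhyankar's lemma, the cohomology sheaves of $h^*E$ on this
component are local systems, in degrees $0$ and $1$. They are given by the
$D/I$-modules of $I$-invariants and $I$-coinvariants of a stalk of $\kl$, so
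they are $p'$-local systems. If $n=2$, then $I=G$ by Lemma \ref{lem:pi1}\,(2),
and they are constant. Hence $h_!h^*E$ is locally acyclic by Proposition
\ref{prop:LA}. This proves all the statements on cohomology.

\emph{Step 2. Fundamental groups.} For $n\geq2$ see Lemma \ref{lem:pi1}. Let
$n=1$, let $Z$ be $U$ or $L$, and let $Z'$ be $Z_0$ or $Z_\eta$. Let $V\to Z$ be
a $p'$-covering and $V'\to Z'$ its pull-back. Step 1, applied to the direct
image of $\F_\ell$, gives
\[
H^i(V,\F_\ell)\cong H^i(V',\F_\ell)\qquad\text{for all }\ell\neq p .
\]
For $i=0$ this says that connected components correspond. So
$\pi_1(Z')\to\pi_1^{p'}(Z)$ is surjective on each component. For $i=1$ it says
that every $\Z/\ell$-torsor over $V'$ extends to $V$, and the extension is again
a $p'$-covering of $Z$. A Galois covering of $Z'$ with solvable group of order
prime to $p$ is a tower of such torsors. It therefore extends to a $p'$-covering
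of $Z$, which by the surjectivity is Galois with the same group. Thus the
prosolvable quotients of the groups $\pi_1^{p'}$ agree.

This finishes (2). It also finishes (1), since for $n=1$ each component of $L_0$
or $L_\eta$ has procyclic $\pi_1^{p'}$, and by the surjectivity so has each
component of $L$.
\end{proof}

\section{Surfaces without Vanishing Cycles}\label{sec:surfaces}

In this section we construct the deformations of Theorem \ref{thm:counter}. Let
$a,b,c\geq2$ be integers, and put
\begin{gather*}
f=m_1+m_2+m_3,\qquad m_1=x^ay,\quad m_2=y^bz,\quad m_3=z^cx,\\
w_1=bc-c+1,\quad w_2=ca-a+1,\quad w_3=ab-b+1,\quad q=abc+1 .
\end{gather*}
Then
\begin{equation}\label{eq:weights}
aw_1+w_2=bw_2+w_3=cw_3+w_1=q .
\end{equation}
So $f$ is homogeneous of degree $q$ for the action
$s\cdot(x,y,z)=(s^{w_1}x,s^{w_2}y,s^{w_3}z)$ of $\G_m$. We assume that
\begin{equation}\label{eq:assume}
q\text{ is a power of }p\qquad\text{and}\qquad p\nmid w_3,
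\end{equation}
and we let $X_0$ be the germ of $V(f)\subset\A^3_K$ at the origin.

The integers $a,b,c$ are prime to $p$. By \eqref{eq:weights}, the $w_i$ are
prime to $p$ and pairwise coprime. The group of Laurent monomials generated by
$m_1,m_2,m_3$ has index $abc+1=q$. It is contained in the group of monomials of
weight divisible by $q$, which also has index $q$, so the two are equal. Choose
a Laurent monomial $t$ of weight $1$. It follows that
\[
\alpha=m_1/m_3,\qquad \beta=m_2/m_3,\qquad t
\]
form a basis of the group of Laurent monomials. On the torus $xyz\neq0$ we have
\begin{equation}\label{eq:torus}
f=t^q\varphi(\alpha,\beta),\qquad \varphi=\alpha^i\beta^k(\alpha+\beta+1)
\end{equation}
for some integers $i,k$.

\begin{lemma}\label{lem:critical}
The critical locus of $f$ in $\A^3_K$ is the closure $\Gamma$ of the orbit of a
point $P$ with $f(P)=1$. The singularity $X_0$ is isolated and has Tjurina
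number $q$. For $s\neq0$ in any algebraically closed extension of $K$, the
surface $f=s^q$ has the single singular point $s\cdot P$, which is of type
$A_{q-1}$.
\end{lemma}

\begin{proof}
We have
\[
f_x=ax^{a-1}y+z^c,\qquad f_y=x^a+by^{b-1}z,\qquad f_z=y^b+cz^{c-1}x .
\]
If one coordinate of a critical point is zero, then all are. On the torus,
\[
xf_x=m_3(a\alpha+1),\qquad yf_y=m_3(\alpha+b\beta),\qquad zf_z=m_3(\beta+c).
\]
Since $abc=-1$ in $K$, these generate the ideal
$\langle\alpha-bc,\ \beta+c\rangle$, which defines one reduced orbit. On this
orbit $\alpha+\beta+1=w_1\neq0$. So $\varphi_0:=\varphi(bc,-c)$ is not zero, and
the orbit contains a point $P$ with $f(P)=1$. Hence $X_0$ is isolated. Since
$f(s\cdot P)=s^q$ and $q$ is a power of $p$, the only singular point of $f=s^q$
is $s\cdot P$.

The derivative of $t^q$ is zero. So by \eqref{eq:torus} the Jacobian ideal on
the torus is also $\langle\varphi_\alpha,\varphi_\beta\rangle$, and $(bc,-c)$ is
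a non-degenerate critical point of $\varphi$. In any characteristic this implies
$\varphi-\varphi_0=\xi\zeta$ for \'etale local coordinates $\xi,\zeta$ of the
$(\alpha,\beta)$-plane. The equation $f=s^q$ now reads
\[
\xi\zeta=s^qt^{-q}-\varphi_0=\vartheta^q,\qquad
\vartheta:=st^{-1}-\varphi_0^{1/q},
\]
and $\xi,\zeta,\vartheta$ are local coordinates at $s\cdot P$.

Finally, \eqref{eq:weights} shows that $f_x,f_y,f_z$ are, up to sign, the
maximal minors of
\[
\begin{pmatrix}
w_1x & w_2y & w_3z\\
bw_3^{-1}y^{b-1} & -w_3^{-1}z^{c-1} & aw_2^{-1}x^{a-1}
\end{pmatrix}.
\]
By the Hilbert--Burch theorem the critical scheme is Cohen--Macaulay. It is
generically reduced, hence it is the reduced curve $\Gamma$. So the Tjurina
number is the order of $f$ on the normalization $s\mapsto s\cdot P$ of $\Gamma$,
which is $q$.
\end{proof}

\begin{proposition}\label{prop:euler}
Let $d\neq0$ be in the maximal ideal of $A$, let $X=V(f-d)$, and let
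$\ell\nmid pw_1w_2w_3$. Then
\[
\dim R^2\Phi(\Lambda_X)_o=
\begin{cases}
0 & \text{if }\Char\Omega=p,\\
q-1 & \text{if }\Char\Omega=0 .
\end{cases}
\]
\end{proposition}

\begin{proof}
Let $\overline X=V(f-dv^q)$ in the weighted projective space
$\P_A(w_1,w_2,w_3,1)$, and let $C=\overline X\cap V(v)$. The chart $x\neq0$ of
$\overline X$ is the quotient of $V(f(1,y,z)-dv^q)\subset\A^3_A$ by $\mu_{w_1}$.
This hypersurface and its section $v=0$ are smooth over $S$ along the special
fibre. For, by the Euler relation, a singular point of $f(1,y,z)=0$ would be a
singular point of $V(f)$ with $x=1$. As $\ell\nmid w_1$, the constant sheaf on
the quotient is a direct summand of the direct image of the constant sheaf. So
it has no vanishing cycles. The charts $y\neq0$ and $z\neq0$ are treated alike.

Thus $C$ has no vanishing cycles, and those of $\overline X$ are supported at
$o$. Proper base change and Proposition \ref{prop:tools}\,(1) give
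\[
\dim R^2\Phi(\Lambda_X)_o=\chi_c\bigl(V(f-d)\subset\A^3_\Omega\bigr)
-\chi_c\bigl(V(f)\subset\A^3_K\bigr).
\]
The surface $V(f)$ consists of the three axes and the product of a curve with
$\G_m$. So its Euler characteristic is $1$.

Outside the torus, $V(f-d)$ consists of three disjoint copies of $\G_m$. Inside
the torus, it is the preimage of a plane under the isogeny $(m_1,m_2,m_3)$ of
degree $q$. This plane, $m_1+m_2+m_3=d$, meets the torus in the complement of
three general lines in $\A^2$, which has Euler characteristic $1$. The isogeny is
a universal homeomorphism in characteristic $p$ and is \'etale in characteristic
zero. So $\chi_c(V(f-d))$ is $1$, respectively $q$.
\end{proof}

\begin{corollary}\label{cor:equal}
We have $\mb(X_0)=q-1$. The polynomial
\[
F=f\bigl((x,y,z)+s\cdot P\bigr)-s^q
\]
defines a $\mb$-constant deformation of $X_0$ over $K[[s]]$, and $X_\eta$ is of
type $A_{q-1}$.
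\end{corollary}

\begin{proof}
Over $W(K)$ the deformation $V(f-p)$ is a smoothing, by the Euler relation. So
$\mb(X_0)=q-1$ by Proposition \ref{prop:euler}. The deformation $V(F)$ is a
translate of $V(f-s^q)$, so it has no vanishing cycles. By Lemma
\ref{lem:critical} the only singular point of its generic fibre lies on $\Sigma$
and is of type $A_{q-1}$. Lemma \ref{lem:conservation} gives
$\mb(X_\eta)=\mb(X_0)$.
\end{proof}

\begin{proposition}\label{prop:mixed}
$X_0$ has a $\mb$-constant deformation over a finite extension of $W=W(K)$ with
$X_\eta$ of type $A_{q-1}$.
\end{proposition}

\begin{proof}
Let $J$ be the affine space over $W$ of polynomials in $x,y,z$ of degree at most
$q$ without constant term. Let $H$ be the $W$-scheme of quadruples
$(u,\xi,\zeta,\vartheta)$ of polynomials of degree at most $q$ such that $u(0)$
is a unit and $\xi,\zeta,\vartheta$ are local coordinates at the origin. It is
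open in an affine space over $W$. Let $\Theta:H\to J$ send a quadruple to the
$q$-jet of $u(\xi\zeta-\vartheta^q)$. The closure $T$ of the image of $\Theta$
is integral and flat over $W$.

The polynomial $F$ of Corollary \ref{cor:equal} has degree at most $q$. Over the
algebraic closure of $K((s))$ it is of type $A_{q-1}$ at the origin, so it lies
in the image of $\Theta$. Hence its specialization $f$ is a $K$-point of $T$.

The image of $\Theta$ contains a dense open subset $T^\circ$ of $T$ on which $p$
is invertible. Choose a prime ideal $\mathfrak p$ of $\mathcal O_{T,f}$ with
$\dim\mathcal O_{T,f}/\mathfrak p=1$ which defines a point of $T^\circ$. The
ring $\mathcal O_{T,f}/\mathfrak p$ is flat and quasi-finite over $W$. It is
therefore finite, since it is local and $W$ is complete. Its normalization $A$
is a complete discrete valuation ring with residue field $K$.

The resulting $A$-point of $J$ is a deformation of $X_0$ containing $\Sigma$.
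Over $\Omega$ its equation is the $q$-jet of some $u(\xi\zeta-\vartheta^q)$. In
characteristic zero $A_{q-1}$ is $q$-determined. So $X_\eta$ is of type
$A_{q-1}$, and $\mb(X_\eta)=q-1=\mb(X_0)$.
\end{proof}

\section{Coverings of the Link}\label{sec:coverings}

In this section we show that the link of $X_0$ has many coverings, and we finish
the proofs. We keep the notation of Section \ref{sec:surfaces}.

\begin{proposition}\label{prop:cover}
Assume \eqref{eq:assume}. Let $Y\to\P^1_K$ be a connected Galois covering with
group $G$, branched over three points with ramification indices $n_1,n_2,n_3$.
If $n_i\mid w_i$ for $i=1,2,3$, then $G$ is a quotient of $\pi_1^t(L_0)$.
\end{proposition}

\begin{proof}
The $n_i$ are prime to $p$, so the covering is tame. Identify $\P^1$ with the
line $m_1+m_2+m_3=0$ in $\P^2$, in such a way that $n_1,n_2,n_3$ belong to the
points $m_2=0$, $m_3=0$, $m_1=0$. On the smooth surface
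$V^\circ=V(f)\smallsetminus\{0\}\subset\A^3_K$ consider the rational map
$\psi=(m_1:m_2:m_3)$ to this line. On the torus it is regular and avoids the
branch points. The rest of $V^\circ$ consists of the three punctured axes.

Along the $x$-axis we have $f_y\neq0$, so $z$ is a local equation of the axis in
$V^\circ$. The relation $y(x^a+y^{b-1}z)=-z^cx$ shows that $y$ is $z^c$ times a
unit. Hence
\[
m_2/m_3=z^{bc+1-c}\cdot\text{unit}=z^{w_1}\cdot\text{unit}.
\]
So $\psi$ is regular there, and the point $m_2=0$ pulls back to $w_1$ times the
$x$-axis. By cyclic symmetry, $m_3=0$ and $m_1=0$ pull back to $w_2$ times the
$y$-axis and $w_3$ times the $z$-axis. By Abhyankar's lemma, the normalization of
$V^\circ\times_{\P^1}Y$ is an \'etale $G$-covering of $V^\circ$. It comes from a
tame covering of a curve, so it is tame along every divisorial valuation.

It remains to see that this covering is connected over $L_0$. The function field
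of $V^\circ$ is $K(\alpha,t)$, and $K(\alpha)$ is that of $\P^1$. The functions
$x,y,z$ have the positive orders $w_1,w_2,w_3$ in $t$. This gives a morphism
$\Spec K(\alpha)((t))\to L_0$. The pull-back of the covering along it is the
spectrum of the field $K(Y)((t))$, which is connected.
\end{proof}

\begin{lemma}\label{lem:arith}
Let $n_1,n_2,n_3\geq2$ be pairwise coprime and prime to $p$, with $n_1$ odd, and
let $M\geq2$. There are $a,b,c\geq M$ such that \eqref{eq:assume} holds and
$n_i\mid w_i$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
Choose a power $Q>1$ of $p$ with $Q\equiv1\bmod n_1n_2n_3$. Let $N$ be the
largest divisor of $Q-1$ all of whose prime factors divide $n_1$. Choose a power
$a\geq M$ of $n_3$ and a power $b\geq M$ of $n_1$ such that
\[
a\equiv1\bmod pn_2,\qquad b\equiv1\bmod n_3,\qquad N\mid b .
\]
Then $Q^a\equiv1\bmod an_2$.

Let $r$ be a prime factor of $n_1$, and $r^e$ the exact power of $r$ in $Q-1$.
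Since $r$ is odd and prime to $a$, the number $Q^a$ generates the cyclic
$r$-group of classes $\equiv1\bmod r^e$ modulo any higher power of $r$. By the
Chinese remainder theorem, the powers of $Q^a$ represent all classes modulo
$bn_1$ which are $\equiv1\bmod N$. So there are arbitrarily large powers $q$ of
$Q^a$ with $q\equiv1+ab\bmod bn_1$.

For such $q$ the number $c=(q-1)/(ab)$ is an integer with $c\equiv1\bmod n_1$
and $c\equiv0\bmod n_2$, and we may assume $c\geq M$. The formulas for the $w_i$
now give $n_i\mid w_i$ and $w_3\equiv1\bmod p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Renumber so that $n_1$ is odd, and take $a,b,c$ from Lemma \ref{lem:arith}. The
multiplicity of $X_0$ is $1+\min\{a,b,c\}$. The other statements are Lemma
\ref{lem:critical}, Corollary \ref{cor:equal}, and Propositions \ref{prop:mixed}
and \ref{prop:cover}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:counter}]
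It suffices to find one covering $Y\to\P^1$ as in Theorem
\ref{thm:counter}\,(3) with $\sum1/n_i<1$, whose degree is prime to $p$ if $p$
is odd. Indeed, $Y$ then has genus at least $2$. For $m$ prime to $p$, its
maximal abelian \'etale covering of exponent $m$ is again Galois over $\P^1$,
with the same ramification indices. This gives quotients of $\pi_1^t(L_0)$ of
unbounded order, and these orders are prime to $p$ if $p$ is odd.

By \cite[XIII, 2.12]{SGA1}, three elements with product $1$ in a finite group of
order prime to $p$ define a connected Galois covering of $\P^1_K$, unramified
outside three points. Its group is the subgroup they generate, and its
ramification indices are their orders.

If $p\geq5$, choose by Dirichlet's theorem a prime $r\geq7$ with
$r\not\equiv0,\pm1\bmod p$. The group $\mathrm{PSL}_2(\F_r)$ has order prime to
$p$. The standard generators of the modular group give a triple with orders
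$2,3,r$.

If $p=3$, take the Suzuki group $\mathrm{Sz}(8)$, of order
$2^6\cdot5\cdot7\cdot13$. Like every non-solvable finite group, it contains three
non-trivial elements of pairwise coprime orders with product $1$
\cite[Corollary 3]{Th}. For these, $\sum1/n_i\leq\frac12+\frac15+\frac17<1$.

If $p=2$, consider the polynomial
\[
g=t^7+t^6+t^5=t^5(t^2+t+1)=1+(t+1)^3(t^4+t+1).
\]
Its derivative is $t^4(t+1)^2$. So $g:\P^1\to\P^1$ is ramified only at
$0,1,\infty$, with indices $5,3,7$, and these points have distinct images. By
Abhyankar's lemma its Galois closure has the same three indices.
\end{proof}

\section{Plane Curves and Examples}

In this section we return to the plane curves of \cite{CGL}, and we illustrate
the results. The \emph{Alexander polynomial} of a plane branch over any
algebraically closed field is, by definition, that of a complex branch with the
same semigroup. Its degree is $\mb$.

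\begin{corollary}\label{cor:branch}
Let $X$ be a $\mb$-constant deformation of a plane branch. Then $X_\eta$ is a
branch. Every root of unity of order prime to $p$ has the same multiplicity in
the Alexander polynomials of $X_0$ and $X_\eta$. If the minimal generators of one
of the two semigroups are prime to $p$, then the semigroups are equal.
\end{corollary}

\begin{proof}
$X_\eta$ is a branch by Theorem \ref{thm:LR}\,(1). The number $1$ is not a root
of either polynomial. Let $e>1$ be prime to $p$, and let $\ell\equiv1\bmod e$ be
a large prime. A faithful character of the Kummer covering of degree $e$ defines
a local system $\kl$ of rank one on the complement of any branch.

In characteristic zero, the dimension of $H^1$ of the complement with
coefficients in $\kl$ is the multiplicity of a primitive $e$-th root of unity in
the Alexander polynomial. This follows from the Wang sequence, since the
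monodromy of a branch has finite order \cite{Le}. For a branch in characteristic
$p$, lift the centres of an embedded resolution to the Witt ring, keeping the
proximity relations, and lift the last strict transform. Its image is a
deformation whose two fibres have the same multiplicity sequence, so it is
$\mb$-constant. By Theorem \ref{thm:LR}\,(2) the description of $H^1$ holds in
characteristic $p$ too. Applying that theorem to $X$ gives the statement on
multiplicities.

Let $\beta_0,\dots,\beta_g$ be the minimal generators of a semigroup. The order
of any root of its Alexander polynomial divides some $\beta_0\beta_i$. If the
$\beta_i$ are prime to $p$, one of our two polynomials therefore divides the
other. They have the same degree, so they are equal. The Alexander polynomial
determines the semigroup \cite{Le}.
\end{proof}

\begin{example}
(1) Let $p=2$. The curve $x^4+y^3+s^4y^2=0$ is parametrized by $x=t^3+st^2$,
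$y=t^4$. Its semigroup at the origin is $\langle3,4\rangle$ for $s=0$ and
$\langle2,7\rangle$ for $s\neq0$. So $\mb=6$ is constant. The multiplicity
changes, so the deformation is not even weakly equisingular in the sense of
\cite{CGL}, although the characteristic is good for the special fibre. The roots
of the Alexander polynomials have orders $6$ and $12$, respectively $14$, in
agreement with Corollary \ref{cor:branch}.

(2) Let $p=13$ and $(a,b,c)=(2,2,3)$. Then $q=13$, the weights are $(4,5,3)$,
and $f=x^2y+y^2z+z^3x$ defines the triple point $S_{12}$. The surface
$f=4s^{13}$ has a singularity $A_{12}$ at $(s^4,6s^5,s^3)$ for $s\neq0$. Both
singularities have $\mb=12$ and Tjurina number $13$. The link of $A_{12}$ is
simply connected. The alternating group on six letters is generated by elements
of orders $4,5,3$ with product $1$. So, by Proposition \ref{prop:cover}, the
link of $S_{12}$ has a connected Galois covering of degree $360$.
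\end{example}

\begin{remark}
Three questions are not decided here.
\begin{enumerate}
\item For $n=1$ we do not know whether Theorem \ref{thm:LR}\,(2) extends to
non-solvable coverings.
\item For $n=2$ we do not know whether the solvable $p'$-coverings of the link
can change. In our examples $H^1(L_0,\F_\ell)=0$ for all $\ell\neq p$ by Theorem
\ref{thm:LR}\,(1), so there are none. Groups of odd order are solvable, and this
is why Corollary \ref{cor:counter} uses the tame fundamental group for $p=2$.
\item The equations in Corollary \ref{cor:equal} have a curve of critical
points, although the surfaces have isolated singularities. We do not know
whether there is a counterexample in which, besides $\mb$, the colength of the
Jacobian ideal is finite and constant.
\end{enumerate}
\end{remark}

\end{document}
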